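\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathrm i}
\newcommand{\s}{\mathfrak s}
\newcommand{\cL}{\mathcal L}
\newcommand{\bS}{\mathbb S}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Stokes matrices of quantum cohomology, isomonodromic difference equations and the Gamma conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth complex projective variety with a $\C^*$-action whose fixed points are isolated. We first show that its equivariant quantum cohomology converges and defines an isomonodromic family of linear difference equations. At a boundary point the family decouples into equations for Gamma functions. From the boundary value we deduce that the canonical solutions of a generic member form an integral basis of the equivariant $K$-group.

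We then let the equivariant parameter tend to zero. This proves, for every such $X$, the conjecture of Iritani and Katzarkov--Kontsevich--Pantev that the Gamma lattice is compatible with the Stokes phenomenon. It also proves the $K$-theoretic form of Dubrovin's conjecture and of Gamma conjecture II. The result covers all rational homogeneous spaces $G/P$ and needs no Fano hypothesis. We do not lift the resulting $K$-classes to exceptional objects.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The Stokes matrices of a linear differential equation are transcendental functions of its coefficients. For the quantum differential equation of a smooth projective variety they are nevertheless expected to be integral. Dubrovin \cite{Du} conjectured that, in the semisimple case, they compute the Euler form in an exceptional basis. Iritani \cite{I1} and Katzarkov--Kontsevich--Pantev \cite{KKP} defined a lattice of solutions by means of the Gamma class, and proposed that it is compatible with the Stokes phenomenon. The two predictions are combined in Gamma conjecture II \cite{GGI}; see also \cite{CDG,I3}.

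These conjectures have mostly been verified one family at a time, using explicit solutions or a mirror. In this paper we prove them, at the level of $K$-theory, for all smooth projective varieties carrying a $\C^*$-action with isolated fixed points.

The strategy is taken from Xu \cite{Xu}. He follows an isomonodromic family to a \emph{caterpillar point}, where the eigenvalues of the leading coefficient separate at successively larger scales. There the system decouples, and its regularized monodromy data are given by Gamma functions. A structure preserved by the deformation can then be checked at that one point. For quantum cohomology the difficulty is to find a boundary point at which the boundary value is known. The equivariant parameter supplies one, at the price of replacing differential equations by difference equations.

\subsection{Integrality of the Stokes data of quantum cohomology}

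Let $X$ be a connected smooth projective variety of dimension $n>0$, on which $T=\C^*$ acts with a finite set $F$ of fixed points. Then $H^*(X)=H^*(X,\C)$ has dimension $N=|F|$, and the Grothendieck group $K(X)$ is free of rank $N$. Choose a basis $\phi_i\in H^{2d_i}(X)$ and write $\tau=\sum\tau^i\phi_i$. Denote by $*=*_\tau$ the big quantum product, by $(\ ,\ )$ the Poincar\'e pairing and by $\chi$ the Euler form. Put
\[E=c_1(X)+\sum_i(1-d_i)\tau^i\phi_i,\qquad \mu\phi_i=(d_i-n/2)\phi_i .\]
The quantum differential equation is the system
\begin{equation}\label{qde}
z\partial_zs=(z^{-1}E*-\mu)s,\qquad z\partial_{\tau^i}s=-\phi_i*s .
\end{equation}
Where the product converges, each $V\in K(X)$ gives a solution \cite{I1}
\begin{equation}\label{gamma}
\s(V)=(2\pi)^{-n/2}L(\tau,z)\,z^{-\mu}z^{c_1(X)}\Big(\widehat\Gamma_X\cup(2\pi\I)^{\deg/2}\operatorname{ch}V\Big).
\end{equation}
Here $L$ is the standard fundamental solution, recalled in Section \ref{sec:notation}, and $\widehat\Gamma_X=\prod\Gamma(1+\delta_j)$ for the Chern roots $\delta_j$ of $TX$.

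Call $\varphi\in\R$ an \emph{admissible phase} at $\tau$ if the numbers $\Im(e^{-\I\varphi}u)$ are different for different eigenvalues $u$ of $E*_\tau$. Let $\mathcal V_u$ be the space of solutions of the first equation in \eqref{qde} such that
\[\limsup_{z\to0}\,|z|\log\|e^{u/z}s(z)\|\le0\quad\text{on both rays }\arg z=\varphi\pm\pi/2 .\]
These spaces form the \emph{Stokes decomposition} of the solution space.

Suppose that $*_\tau$ is semisimple, with normalized idempotents $\Psi_i$ and eigenvalues $u_i$. Then near $\tau$ the system \eqref{qde} has unique solutions $y_i$ with $e^{u_i/z}y_i\to\Psi_i$ as $z\to0$ in a sector slightly larger than $|\arg z-\varphi|\le\pi/2$ \cite[\S2.5]{GGI}. The Stokes matrix has entries $(y_i(e^{-\pi\I}z),y_j(z))$.

\begin{thm}\label{main}
The big quantum product of $X$ converges on a connected neighbourhood $U$ of the large radius limit, and the following hold.
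\begin{itemize}
\item[(a)] For generic $\tau\in U$ the product is semisimple and $E*_\tau$ has distinct eigenvalues.
\item[(b)] For every $\tau\in U$ and every admissible phase, $K(X)=\bigoplus_uK_u$, where $\s(K_u)$ spans $\mathcal V_u$. The Euler form has determinant $1$ on each $K_u$, and $\chi(K_u,K_{u'})=0$ if $\Im(e^{-\I\varphi}u)<\Im(e^{-\I\varphi}u')$.
\item[(c)] If $*_\tau$ is semisimple, then $y_i=\s(\mathcal E_i)$ for a $\Z$-basis $\mathcal E_1,\dots,\mathcal E_N$ of $K(X)$. The Stokes matrix is $(\chi(\mathcal E_i,\mathcal E_j))$. It is upper unitriangular when the $\Im(e^{-\I\varphi}u_i)$ are in decreasing order.
\end{itemize}
\end{thm}

Part (b) is the compatibility predicted in \cite{I1,KKP}, over $\Z$ and with no semisimplicity assumption. Part (c) is the topological form of Gamma conjecture II \cite{I3}.

\begin{rmk}
The conjectures in \cite{Du,GGI} also ask that the $\mathcal E_i$ be the classes of a full exceptional collection in $D^b(X)$. We do not prove this. In the present generality it would include the existence of such a collection.
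\end{rmk}

\subsection{An isomonodromic family of difference equations}

Write $H_T^*(\mathrm{pt})=\C[\lambda]$ and $K_T(\mathrm{pt})=\Z[t^{\pm1}]$, with $c_1(t)=\lambda$. For $V\in K_T(X)$, formula \eqref{gamma} has an equivariant version $\s(V)(\lambda,\tau,z)$, in which $t$ acts as $e^{2\pi\I\lambda/z}$. Put
\[\Omega=\{b=(\log\lambda,\tau):0<|\lambda|<2,\ \tau\in U\},\qquad \s_b(V)(x)=\s(V)(\lambda,\tau,\lambda/x).\]
Here $z$ and $x=\lambda/z$ lie on the universal cover of $\C^*$. In Section \ref{sec:limit} we prove

\begin{thm}\label{diffthm}
For a suitable convex $U$, the equivariant quantum product and the functions $\s(V)$ are holomorphic for $|\lambda|<2$, $\tau\in U$, $z\ne0$. The $\s_b(V)$ contain a fundamental system of solutions of a difference equation
\begin{equation}\label{diff}
y(x+1)=A(b,1/x)\,y(x),
\end{equation}
where $A$ is holomorphic and invertible near $\Omega\times\{0\}$. The set $\Omega^\circ$ on which $A(b,0)$ has distinct eigenvalues is nonempty.
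\end{thm}

For $b\in\Omega^\circ$ let $\Xi_b=\{\xi\in\C:e^\xi\text{ is an eigenvalue of }A(b,0)\}$. Call $\theta\in\R$ \emph{admissible for $b$} if
\[h_\theta(\xi)=\Im(e^{\I\theta}\xi)\]
is injective on $\Xi_b$. For such $\theta$, each $\xi\in\Xi_b$ determines, up to a scalar, a canonical solution $y_\xi^\theta$. It behaves like $e^{\xi x}$ on a half-plane with bisector $\arg x=\theta$ (Proposition \ref{canonical}). Let $\langle V,V'\rangle$ be the constant term of the equivariant Euler form $\chi_T(V,V')\in\Z[t^{\pm1}]$. In Section \ref{sec:integral} we prove

\begin{thm}\label{eqthm}
Let $b\in\Omega^\circ$ and let $\theta$ be admissible for $b$. After rescaling, $y^\theta_\xi=\s_b(V_\xi)$, where $(V_\xi)_{\xi\in\Xi_b}$ is a $\Z$-basis of $K_T(X)$ with
\[V_{\xi+2\pi\I}=tV_\xi,\qquad\langle V_\xi,V_\xi\rangle=1,\qquad \langle V_\xi,V_{\xi'}\rangle=0\ \text{ if }h_\theta(\xi')<h_\theta(\xi).\]
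\end{thm}

The conclusion is invariant under deformation of $b$, and we check it near the large radius limit $q=0$. There the eigenvalues of $A(b,0)$ have size $|q|^{-\omega_p}$, where $\omega_p$ is the weight of an ample class at $p\in F$. When these weights are distinct, this is the caterpillar regime of \cite{Xu}.

\subsection{Application: homogeneous spaces and other examples}

If a torus acts with finitely many fixed points, so does a generic one-parameter subgroup. Hence

\begin{cor}
Theorem \ref{main} holds for every rational homogeneous space $G/P$, in all Lie types. It also holds for all smooth projective spherical varieties, all Bott--Samelson varieties, and the Hilbert schemes of points on smooth projective toric surfaces.
\end{cor}

Gamma conjecture II, including its categorical part, is known for projective spaces and Grassmannians \cite{GGI,CDG}, toric Fano varieties \cite{FZ} and quadrics \cite{HK}, among other examples. A non-semisimple version for Fano complete intersections is in \cite{SS}. For general $G/P$, Chow \cite{Ch} identified the single solution corresponding to $\mathcal O_X$ (Gamma conjecture I). To our knowledge, parts (b) and (c) were open for general $G/P$.

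Generic semisimplicity is known for toric varieties \cite{I4} and coadjoint varieties \cite{PS}. We expect that it can also be extracted in general from the blowup formula \cite{I5}, and we regard (b) and (c) as the main results. Full exceptional collections on all $G/P$ were constructed in \cite{SvdK}; we do not compare their classes with the $\mathcal E_i$.

\begin{rmk}
Besides the strategy of \cite{Xu}, the proof borrows the following.
\begin{itemize}
\item Shift operators go back to Seidel and Okounkov--Pandharipande. We use them in Iritani's form \cite{I2}, and Lemma \ref{poles} repeats his localization computation over an orbifold base.
\item The factorization in Proposition \ref{reglimit}, and the use of poles to determine its first factor, are due to Givental \cite{Gi}.
\item The degree conditions in Section \ref{sec:boundary} are those of $K$-theoretic stable envelopes \cite{Ok}.
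\item Canonical solutions of difference equations go back to Birkhoff \cite{Bi}. For their isomonodromic deformations see \cite{Bo,Kr}.
\end{itemize}
Equivariant Stokes bases of projective spaces were computed in \cite{TV}. Periodic sets of exponents such as $\Xi_b$ also occur in 2d--4d wall-crossing \cite{GMN}.
\end{rmk}

\medskip
Section \ref{sec:stokes} contains the facts about difference equations that we need. Section \ref{sec:limit} studies the regularized limit at $q=0$ and proves Theorem \ref{diffthm}. Section \ref{sec:integral} proves Theorem \ref{eqthm}. Section \ref{sec:app} passes to $\lambda=0$ and proves Theorem \ref{main}.

\section{Stokes phenomenon for difference equations}\label{sec:stokes}

In this section \eqref{diff} is any family of equations with $A$ holomorphic and invertible near $\Omega\times\{0\}$. Section \ref{sec:can} constructs the canonical solutions, and Section \ref{sec:growth} characterizes them by their growth. We write $t=e^{2\pi\I x}$.

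\subsection{Canonical solutions}\label{sec:can}

The set $\Xi_b$ is a union of $N$ cosets of $2\pi\I\Z$. So an admissible $\theta$ has $\cos\theta\neq0$, and $h_\theta(\Xi_b)$ is a union of $N$ disjoint arithmetic progressions with the same step. In particular it is discrete, and admissibility is an open condition on $(b,\theta)$. Put $\mathbb H_\theta=\{\Re(e^{-\I\theta}x)>r\}$, with $r$ large and $|\arg x-\theta|<\pi/2$.

\begin{pro}\label{canonical}
Let $\theta$ be admissible for $b$, let $\xi\in\Xi_b$, and let $f$ be an eigenvector of $A(b,0)$ with eigenvalue $e^\xi$. Then \eqref{diff} has a holomorphic solution on $\mathbb H_\theta$ of the form
\[y^\theta_\xi=e^{\xi x}x^\rho\big(f+O(1/x)\big).\]
It can be chosen locally holomorphic in $b$, with a locally uniform error term.
\end{pro}

\begin{proof}
Replacing $x$ by $-x$ if necessary, assume $\cos\theta>0$. Work in an eigenbasis beginning with $f$, and put $y=\eta\cdot(1,g/x)$ with $\eta$ scalar. The equation becomes
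\[g(x+1)=Dg(x)+\beta+x^{-1}\mathcal N(x^{-1},g(x)),\qquad \eta(x+1)=(A_{11}+A_{12}\,g/x)\,\eta(x).\]
Here $\beta$ is constant, and $\mathcal N$ is holomorphic near $\{0\}\times\C^{N-1}$. The matrix $D$ is diagonal, with entries $e^{\xi'-\xi}\ne1$ for $\xi'\in\Xi_b$.

Consider the Banach algebra of functions
\[c+\int_0^\infty\exp(-se^{-\I\theta}x)\,\hat g(s)\,ds,\qquad\text{with norm}\quad |c|+\int_0^\infty|\hat g(s)|e^{-rs}ds .\]
The norm dominates the supremum on $\mathbb H_\theta$, and $1/x$ has norm $1/r$. The shift $\mathsf T:x\mapsto x+1$ fixes $c$ and multiplies $\hat g$ by $\exp(-se^{-\I\theta})$. By admissibility, no entry of $D$ lies in the closure of this spiral. So $\mathsf T-D$ has an inverse whose norm is bounded independently of $r$. For large $r$ the map
\[g\mapsto(\mathsf T-D)^{-1}\big(\beta+x^{-1}\mathcal N(x^{-1},g)\big)\]
is a contraction of a ball of fixed radius. This gives a bounded solution $g$.

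Since $A_{12}=O(1/x)$, the coefficient in the equation for $\eta$ is $e^\xi(1+1/x)^\rho(1+\epsilon(x))$, with $\rho$ constant and $\epsilon=O(x^{-2})$. Take $\eta=e^{\xi x}x^\rho\prod_{k\ge0}(1+\epsilon(x+k))^{-1}$. The product is $1+O(1/x)$ on $\mathbb H_\theta$. Each step is holomorphic and locally uniform in $b$.
\end{proof}

We choose these solutions for representatives $\xi_1,\dots,\xi_N$ of the cosets, and put $y^\theta_{\xi+2\pi\I}=ty^\theta_\xi$. Every holomorphic solution on $\mathbb H_\theta$ equals $\sum_jc_j(t)y^\theta_{\xi_j}$, with $c_j$ periodic in $x$. Since $t$ maps $\mathbb H_\theta$ onto $\C^*$, each $c_j$ is holomorphic on $\C^*$. Their Laurent series give a unique expansion $y=\sum_{\xi\in\Xi_b}c_\xi y_\xi^\theta$.

\subsection{Growth and uniqueness}\label{sec:growth}

We write $y\preceq_\gamma e^{\eta x}$ if $\|y\|\le C|x|^C|e^{\eta x}|$ for all large $x$ within distance $1$ of the ray $\arg x=\gamma$.

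\begin{lem}\label{growth}
Let $y=\sum c_\xi y^\theta_\xi$.
\begin{itemize}
\item[(i)] If $|\gamma-\theta|<\pi/2$ and $y\preceq_\gamma e^{\eta x}$, then $c_\xi=0$ whenever $\Re((\xi-\eta)e^{\I\gamma})>0$.
\item[(ii)] If $\eta\in\Xi_b$ and $y\preceq_\gamma e^{\eta x}$ for a dense set of $\gamma\in(\theta-\pi/2,\theta+\pi/2)$, then $y\in\C y^\theta_\eta$.
\end{itemize}
\end{lem}

\begin{proof}
The coefficient of $t^k$ in a holomorphic function $c$ on $\C^*$ is the integral of $c\,t^{-k}$ over any segment $[x,x+1]$. Letting $x\to\infty$ along the ray, we see that
\begin{equation}\label{fourier}
\text{this coefficient vanishes if } c\preceq_\gamma e^{\eta x}\text{ and }\Re\big((2\pi\I k-\eta)e^{\I\gamma}\big)>0 .
\end{equation}
In (i), Proposition \ref{canonical} gives $c_j\preceq_\gamma e^{(\eta-\xi_j)x}$, so \eqref{fourier} applies. In (ii), $c_\xi\ne0$ forces $(\xi-\eta)e^{\I\theta}\in\R_{\le0}$ by (i). Then $\xi=\eta$ by admissibility.
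\end{proof}

\section{Regularized limit of the equivariant quantum differential equation}\label{sec:limit}

Section \ref{sec:notation} recalls the fundamental solution and the shift operator. Section \ref{sec:poles} shows that $K$-theory prescribes the poles of the fundamental solution. Section \ref{sec:reg} uses this to control the limit $q\to0$, and Section \ref{sec:pfdiff} proves Theorem \ref{diffthm}.

\subsection{The fundamental solution and the shift operator}\label{sec:notation}

Lift the $\phi_i$ to homogeneous equivariant classes, in such a way that $c_1(X)$ lifts to $c_1^T(X)$. This is possible because $c_1(X)\ne0$, the variety $X$ being rational. Let $H\cong H^*(X)$ be the span of the lifts, so that $H_T^*(X)=H[\lambda]$. For $\lambda\ne0$, restriction to the fixed points identifies $H$ with $\C^F$.

Let $\omega\in H$ lift an integral ample class, and write $\omega|_p=\omega_p\lambda$. The differences $\omega_p-\omega_{p'}$ are integers. We write $\tau=\sigma+\omega\log q$. In a formula attached to $p\in F$, the letter $w$ runs over the weights of $T_pX$, which are nonzero integers.

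Equivariant Gromov--Witten invariants define a power series $\cL$ in $(q,\sigma)$ by
\[(\cL^{-1}\alpha,\beta)=(\alpha,\beta)+\sum_{d,k}\frac{q^{\omega\cdot d}}{k!}\Big\langle\alpha,\sigma,\dots,\sigma,\frac{\beta}{z-\psi}\Big\rangle_{0,k+2,d},\]
and $L=\cL q^{-\omega/z}$. We use the following standard properties \cite{Gi,I2}:
\begin{gather}
z\partial_{\sigma^i}\cL=-\phi_i*\cL,\qquad zq\partial_q\cL=\cL\,\omega-\omega*\cL,\qquad\cL|_{q=0}=e^{-\sigma/z},\label{Leq}\\
(\cL(-z)\alpha,\cL(z)\beta)=(\alpha,\beta),\qquad\cL^{-1}1=1+\sigma/z+O(z^{-2}).\label{Lprop}
\end{gather}
Solving \eqref{Leq} order by order shows that the coefficients of $\cL$ are rational in $(\lambda,z)$. For $z\ne0$ their poles lie where $x(\omega_p-\omega_{p'})$ is a nonzero integer for some $p,p'$. Also $\det\cL=e^{-f/z}$, with $f$ independent of $z$.

Let $V_p\in\Z[t^{\pm1}]$ be the restriction of $V\in K_T(X)$ to $p$. Put
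\[G_p=\prod_wz^{wx}\Gamma(1+wx),\qquad Y=L\circ\diag(G_p):\C^F\to H,\]
\[\s(V)=(z/2\pi)^{n/2}\,Y\big(V_p(e^{2\pi\I x})\big)_{p\in F}.\]
This is \eqref{gamma} written with equivariant classes. Hence it is regular at $\lambda=0$, where it reduces to \eqref{gamma}. It satisfies
\begin{equation}\label{eqqde}
z\partial_{\tau^i}\s=-\phi_i*\s,\qquad(z\partial_z+\lambda\partial_\lambda)\s=(z^{-1}E*-\mu)\s,
\end{equation}
the second equation expressing homogeneity. From \eqref{Lprop} and $\Gamma(1+a)\Gamma(1-a)=\pi a/\sin\pi a$ we get
\begin{equation}\label{pairing}
\big(\s(V)(\lambda,\tau,e^{-\pi\I}z),\,\s(V')(\lambda,\tau,z)\big)=\sum_p\frac{V_p(t^{-1})V'_p(t)}{\prod_w(1-t^{-w})}=\chi_T(V,V').
\end{equation}

The theorem on shift operators \cite[Theorem 3.14]{I2} takes the following form. The matrix $\bS(\lambda,\tau,z)=Y(\lambda,\tau,z)Y(\lambda-z,\tau,z)^{-1}$ and its inverse have entries in $\C[\lambda,z][[q,\sigma]]$, up to a power of $q$. Indeed, $q^{-\omega_p}G_p(x)/G_p(x-1)$ is the fixed point factor in that theorem, up to a power of $q$ independent of $p$. As $t$ is periodic in $x$,
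\begin{equation}\label{shift}
\s(V)(\lambda,\tau,z)=\bS(\lambda,\tau,z)\,\s(V)(\lambda-z,\tau,z).
\end{equation}

Finally, consider the Bia{\l}ynicki-Birula cells tangent to the positive, respectively negative, weight spaces. The structure sheaves of their closures form two $\Z[t^{\pm1}]$-bases of $K_T(X)$. The form $\chi_T$ is unimodular, and $K_T(X)/(t-1)=K(X)$; see \cite{BB} and \cite[Ch.~5]{CG}. Let $P^\pm_{pp'}(t)$ be the restriction to $p$ of the basis element attached to $p'$. Then
\begin{equation}\label{cells}
P^\pm_{pp}=e^\pm_p:=\prod_{\pm w<0}(1-t^{-w}),\qquad P^\pm_{pp'}=0\ \text{ for }p\ne p'\text{ unless }\pm(\omega_{p'}-\omega_p)>0 .
\end{equation}

\subsection{Cancellation of poles}\label{sec:poles}

Formula \eqref{shift} shows that $\s(V)$ is regular at integer values of $x$. We need the same at all rational values.

\begin{lem}\label{poles}
Fix $\lambda\ne0$ and a rational number $x_0\ne0$, and put $z=\lambda/x$. For $V\in K_T(X)$, every coefficient of the series $\cL\cdot(q^{-\omega_px_0}G_pV_p)_{p\in F}$ is regular at $x=x_0$.
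\end{lem}

\begin{proof}
By \eqref{Leq}, the coefficients of $\cL(\sigma)\cL(0)^{-1}$ are polynomial in $x$. So we may take $\sigma=0$. Write $x_0=k/m$ in lowest terms and put $\epsilon=x-x_0$. Let $X'$ be the fixed locus of $\mu_m\subset T$.

Let $\mathcal M\subset\C[[\epsilon]]^F$ be the $\C[[\epsilon]]$-span of the vectors $(V_p(e^{2\pi\I x}))_p$. By localization in $K$-theory at $e^{2\pi\I x_0}$ and the Chern character \cite[Ch.~5]{CG}, $\mathcal M$ is also the span of the restrictions of $H^*_T(X')$, with equivariant parameter $\epsilon$. By Poincar\'e duality on $X'$, it is its own dual for the pairing
\begin{equation}\label{PD}
\sum_pf_pf'_p\Big/\prod_{m\mid w}(w\epsilon).
\end{equation}

Let $\mathcal P$ be the projective line with one orbifold point, of order $m$, at $\infty$. A second copy of $\C^*$ rotates $\mathcal P$, with tangent weights $z$ at $0$ and $-z/m$ at $\infty$. Let $\mathcal X\to\mathcal P$ be the $X$-bundle associated with the line bundle of degree $x_0$ having weights $\lambda$ at $0$ and $\lambda-x_0z=\epsilon z$ at $\infty$. It is a smooth projective orbifold. Its fibre over $\infty$ is $[X/\mu_m]$, and the twisted sector of a generator of $\mu_m$ has cohomology $H_T^*(X')$.

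Consider the genus zero two-point invariants of $\mathcal X$ in section classes. Insert $\alpha\in H$ pushed forward from the fibre over $0$, and $\beta\in H^*_T(X')$ from this twisted sector. The invariants are polynomial in $(\lambda,z)$, because $\mathcal X$ is proper. We compute their generating series by virtual localization \cite{GP,Liu}.

A fixed stable map consists of the section through some $p\in F$, together with possibly empty trees in the two fixed fibres. The section has $\omega$-degree $\omega_px_0$. Its normal bundle is a sum of line bundles of degrees $wx_0$. The inverse Euler class of $H^0-H^1$ of such a summand is
\[z^{-\lfloor wx_0\rfloor-1}\,\Gamma(wx-\lfloor wx_0\rfloor)/\Gamma(1+wx).\]
For example, when $wx_0\ge0$ the weights of $H^0$ are $w\lambda-jz$ with $0\le j\le wx_0$.

The trees over $0$ contribute $(\cL^{-1}\alpha)_p$. Up to a nonzero constant, the trees over $\infty$ contribute $(\cL'\beta)_p$. Here $\cL'\beta$ is $\beta$ plus a series, in positive fractional powers of $q$, of classes proportional to
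\[\mathrm{ev}_{1*}\big(\mathrm{ev}_2^*\beta/(-z/m-\psi)\big).\]
These come from two-pointed twisted maps to $[X/\mu_m]$. Expanded in $1/z$, they are homogeneous elements of $H_T^*(X')[[1/z]]$ with equivariant parameter $\epsilon z$. So they lie in $\mathcal M$, and $\cL'$ is an automorphism of $\mathcal M[[q^{1/m}]]$.

Writing $\{\cdot\}$ for the fractional part, we conclude that
\[\sum_pq^{\omega_px_0}G_p^{-1}(\cL^{-1}\alpha)_p\,(\cL'\beta)_p\prod_wz^{\{wx_0\}+w\epsilon-1}\,\Gamma(\{wx_0\}+w\epsilon)\]
has coefficients regular at $\epsilon=0$. The last product is $1/\prod_{m\mid w}(w\epsilon)$ times the restriction of an invertible characteristic class of the $\mu_m$-eigenbundles of $TX|_{X'}$. By self-duality for \eqref{PD}, the vector $(q^{\omega_px_0}G_p^{-1}(\cL^{-1}\alpha)_p)_p$ has coefficients in $\mathcal M$.

Thus the matrix $\cL\diag(q^{-\omega_px_0}G_p)P^\pm$, where $\pm$ is the sign of $x_0$, has an inverse that is regular at $x_0$. Up to a power of $q$, its determinant is $\det\cL\cdot\prod_pG_pe_p^\pm$. This is a unit at $x_0$, because the zeros of $e_p^\pm$ cancel the poles of $G_p$. So the matrix itself is regular.
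\end{proof}

The lemma remains true with $q^{-\omega_px}$ in place of $q^{-\omega_px_0}$, if we expand in $\log q$. Indeed, multiplication by $(e^{-\omega_p\epsilon\log q})_p$ preserves $\mathcal M$.

\subsection{The regularized limit}\label{sec:reg}

In this subsection $\lambda=1$. By the reflection formula and Stirling's formula, $G_pe_p^\pm$ is holomorphic and nonzero on $\pm\Re x>0$, and there
\begin{equation}\label{stirling}
G_pe_p^\pm=C_p^\pm x^{n/2}e^{\kappa_p^\pm x}\big(1+O(1/x)\big)
\end{equation}
with constants $C_p^\pm\ne0$ and $\kappa_p^\pm$. Let $M$ be a positive common multiple of all the weights. Put $\Sigma=\frac1M\Z\setminus\{0\}$ and $\delta=1/(5M)$. Let $\mathcal D$ be the set of points of $\C$ at distance more than $\delta$ from $\Sigma$.

\begin{pro}\label{reglimit}
There is a holomorphic change of coordinates $(q,\sigma)\mapsto(q,v)$ near the origin, with $v=\diag(v_p)$, such that
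\[\cL=R(x;q,v)\,e^{-xv}.\]
The matrix $R$ is holomorphic for $x\in\mathcal D$ and small $(q,v)$, and $R=1+O(q)$ uniformly on $\mathcal D$.
\end{pro}

\begin{proof}
{\bf The formal factorization.} At $q=0$ the connection in \eqref{Leq} is diagonal, and multiplication by a generic element of $H$ has distinct eigenvalues. So a gauge transformation over $\C[[q,\sigma]][[1/x]]$, equal to $1$ at $q=0$, diagonalizes the connection in that direction. By flatness it does so in all directions.

Integrating the diagonal equations gives a solution $\widehat Re^{-xv}$ of \eqref{Leq}. Here $v_p=\sigma|_p+O(q)$, and $\widehat R=1+O(q)$ has entries in $\C[[q,\sigma]][[1/x]]$. The solution of \eqref{Leq} over $\C((1/x))$ is unique. Hence the coefficients of $R:=\cL e^{xv}$ are rational functions of $x$ that are regular at $\infty$. Also $R(0)=1$. We regard $R$ as a formal series in $(q,v)$.

{\bf Convergence.} For rational $x_0\neq0$ of sign $\pm$, let $B^{x_0}$ be the matrix with zero diagonal and
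\[B^{x_0}_{pp'}=q^{(\omega_{p'}-\omega_p)x_0}\,e^{(v_{p'}-v_p)x}\,\frac{G_pe_p^\pm}{G_{p'}e_{p'}^\pm}\cdot\frac{P^\pm_{pp'}}{e_p^\pm}\qquad(p\ne p').\]
Lemma \ref{poles} says that $R(1+B^{x_0})$ is regular at $x_0$. So the poles of $R$ lie in $\Sigma$. Writing $[\,\cdot\,]_{x_0}$ for the principal part, the partial fraction expansion gives
\begin{equation}\label{RH}
R=1-\mathcal BR,\qquad\text{where}\quad\mathcal BR=\sum_{x_0\in\Sigma}\Big([RB^{x_0}]_{x_0}(x)-[RB^{x_0}]_{x_0}(0)\Big).
\end{equation}

Let $\mathcal B$ act on the Banach space of bounded holomorphic matrix functions on $\mathcal D$, taking principal parts on the annuli $\delta<|x-x_0|<2\delta$. By Cauchy's formula, the supremum of a principal part on $|x-x_0|>\delta$ is at most a constant times the supremum of the function on the annulus. By \eqref{cells} and \eqref{stirling}, on that annulus
\[\|B^{x_0}\|\le C|q|^{|x_0|}e^{C|x_0|}\qquad(|q|,\|v\|\le1).\]
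So $\mathcal B$ is a holomorphic operator-valued function of $(q^{1/M},v)$ near the origin, and it vanishes at $q=0$. Therefore \eqref{RH} has a unique formal solution, namely the convergent series $\sum_j(-\mathcal B)^j1$.

Finally, \eqref{Lprop} gives $\sigma=(v-R'(0))1$. Thus $\sigma$ is holomorphic in $(q,v)$, and the inverse function theorem applies.
\end{proof}

Put $\xi_p=\kappa^+_p-v_p-\omega_p\log q$ and $r_p(V)=V_p/e_p^+$. For $x\in\mathcal D$ with $\Re x>0$, we obtain
\begin{equation}\label{leading}
\s_b(V)(x)=(2\pi)^{-n/2}R(x)\,\diag\Big(C_p^+e^{\xi_px}\big(1+O(1/x)\big)\Big)\,\big(r_p(V)\big)_{p\in F}.
\end{equation}
This formula describes the boundary value of the family.

\subsection{The proof of Theorem \ref{diffthm}}\label{sec:pfdiff}

By Proposition \ref{reglimit} and homogeneity, $\cL$ converges for $\lambda$ near $1$ and $x\in\mathcal D$. So the series $\phi_i*=-z(\partial_{\sigma^i}\cL)\cL^{-1}$ and $\bS^{\pm1}$ converge in a polydisc, uniformly for $(\lambda,z)$ in some nonempty open set.

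Their coefficients of $q^j\sigma^I$ are polynomials in $(\lambda,z)$ of degree $O(1+|j|+|I|)$. This follows from homogeneity, since $|c_1(X)\cdot d|\le C\,\omega\cdot d$ for effective $d$. A polynomial of degree $l$ bounded by $1$ on a fixed open set is bounded by $C^l$ on any fixed bounded set. Hence these series converge for $|\lambda|,|z|<3$ when $|q|$ and $\|\sigma\|$ are small. Let $U$ be the corresponding convex set of points $\sigma+\omega\log q$.

The equation for $\cL$ in $q$ now has a regular singularity. So $\cL$ converges for all these $(\lambda,\tau)$ and $z\ne0$, locally uniformly away from the poles of its coefficients. Apply Lemma \ref{poles} and the maximum principle on a small disc around each pole. It follows that $\s(V)$ is holomorphic. By \eqref{pairing}, a $\Z[t^{\pm1}]$-basis of $K_T(X)$ gives a basis of $H$ at every point $(\lambda,\tau,z)$.

At fixed $x$, the equations \eqref{eqqde} become the deformation equation
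\begin{equation}\label{iso}
d_b\s_b=\Big(\frac x\lambda\Big(E*\,d\log\lambda-\sum_i\phi_i*\,d\tau^i\Big)-\mu\,d\log\lambda\Big)\s_b .
\end{equation}
Put $b'=(\log\lambda+\log(1+1/x),\tau)$. By \eqref{shift},
\[\s_{b'}(V)(x+1)=\bS(\lambda+\lambda/x,\tau,\lambda/x)\,\s_b(V)(x).\]
Now transport from $b'$ to $b$ by \eqref{iso}, at the fixed value $x+1$. The segment has length $O(1/x)$, while the coefficient in \eqref{iso} is affine in $x$. After parametrizing the segment by $[0,1]$, we get an equation whose coefficient is holomorphic in $1/x$ at $0$. This proves \eqref{diff}.

In \eqref{leading} the $r_p$ are periodic and $R^{\pm1}$ is bounded. Also $R(x+1)-R(x)\to0$ along a nonreal ray, by Cauchy's estimate. So near $q=0$ the eigenvalues of $A(b,0)$ are the $e^{\xi_p}$. They are distinct for generic $v$. \qed

\section{Integrality of canonical solutions via isomonodromy deformation}\label{sec:integral}

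Extend $\s_b$ and $\chi_T$ to $K_T(X)\otimes_{\Z[t^{\pm1}]}\mathcal O(\C^*)$. By Theorem \ref{diffthm} we have $y_\xi^\theta=\s_b(V^\theta_\xi)$, where the $V^\theta_{\xi_j}$ form a basis of this module. Rescalings will always preserve the relation $V^\theta_{\xi+2\pi\I}=tV^\theta_\xi$.

\begin{defi}
The pair $(b,\theta)$ is \emph{integral} if the $V_\xi^\theta$ can be rescaled to form a $\Z$-basis of $K_T(X)$ with $\langle V_\xi^\theta,V_\xi^\theta\rangle=1$.
\end{defi}

Sections \ref{sec:rot} and \ref{sec:iso} show that this property depends neither on $\theta$ nor on $b$. Section \ref{sec:boundary} checks it near the boundary.

\subsection{Stokes matrices and the Euler form}\label{sec:rot}

Fix $b\in\Omega^\circ$. For $\theta<\theta'$ let $\mathcal C(\theta,\theta')$ be the cone $\{se^{-\I\gamma}:s\ge0,\ \theta\le\gamma\le\theta'\}$. We say that a matrix $(S_{\eta\xi})$ indexed by $\Xi_b$ is \emph{supported} in a cone if $\xi-\eta$ lies in that cone whenever $S_{\eta\xi}\ne0$.

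Let $\theta<\theta'<\theta+\pi$ be admissible. Define the Stokes matrices $S',S''$ by
\[V^{\theta'}_\xi=\sum_\eta V^\theta_\eta S'_{\eta\xi},\qquad V^{\theta+\pi}_\xi=\sum_\eta V^{\theta'}_\eta S''_{\eta\xi}.\]
Apply Lemma \ref{growth}(i) on the overlaps of the half-planes. It shows that $S'$ is supported in $\mathcal C(\theta,\theta')$ and $S''$ in $\mathcal C(\theta',\theta+\pi)$. The same holds for their inverses. These two cones share no nonzero difference of elements of $\Xi_b$, because $\theta$ and $\theta'$ are admissible.

All these matrices are triangular for $h_\theta$: the $(\eta,\xi)$ entry vanishes unless $h_\theta(\eta)\ge h_\theta(\xi)$. As $h_\theta(\Xi_b)$ is discrete, each entry of a product is a finite sum. The matrix $S=S'S''$ expresses the $V^{\theta+\pi}_\xi$ through the $V^\theta_\eta$.

By \eqref{pairing},
\[\chi_T(V_\xi^{\theta+\pi},V_\eta^\theta)=\big(y_\xi^{\theta+\pi}(e^{\pi\I}x),y_\eta^\theta(x)\big)\preceq_\gamma e^{(\eta-\xi)x}\qquad\text{for }|\gamma-\theta|<\pi/2 .\]
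By \eqref{fourier} and admissibility, the constant term vanishes for $\xi\ne\eta$. Since $\chi_T$ is nondegenerate, we can rescale either family so that
\begin{equation}\label{dual}
\langle V^{\theta+\pi}_\xi,V^\theta_\eta\rangle=\delta_{\xi\eta}.
\end{equation}
With this normalization,
\begin{equation}\label{gram}
\langle V_\xi^\theta,V_\eta^\theta\rangle=(S^{-1})_{\eta\xi},\qquad\langle V^{\theta+\pi}_\xi,V^{\theta+\pi}_\xi\rangle=S_{\xi\xi}.
\end{equation}
In particular $\langle V_\xi^\theta,V_\eta^\theta\rangle=0$ if $h_\theta(\eta)<h_\theta(\xi)$.

\begin{lem}\label{rotate}
If $(b,\theta)$ is integral for one admissible $\theta$, then it is integral for all of them.
\end{lem}

\begin{proof}
The form $\chi_T$ is unimodular. So by \eqref{dual} and \eqref{gram}, $(b,\theta)$ is integral if and only if $(b,\theta+\pi)$ is. Assume that both are. Then $S$ has integer entries and diagonal $1$. It remains to treat $\theta'$ between $\theta$ and $\theta+\pi$.

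Rescale the $V^{\theta'}_\xi$ so that $S'$, and hence $S''$, has diagonal $1$. For $\eta\ne\xi$,
\[S_{\eta\xi}=S'_{\eta\xi}+S''_{\eta\xi}+\sum_{h_\theta(\xi)<h_\theta(\zeta)<h_\theta(\eta)}S'_{\eta\zeta}S''_{\zeta\xi}.\]
At most one of the first two terms on the right is nonzero. Induction on the number of $\zeta$ in the sum shows that $S'$ and $S''$ have integer entries. So does $S'^{-1}$. A holomorphic function on $\C^*$ with integer Laurent coefficients is a Laurent polynomial. Hence the $V_\xi^{\theta'}$ form a $\Z$-basis of $K_T(X)$. Finally, \eqref{dual} and the conditions on the supports give
\[\langle V_\xi^{\theta'},V_\xi^{\theta'}\rangle=\sum_\eta(S''^{-1})_{\eta\xi}S'_{\eta\xi}=1.\qedhere\]
\end{proof}

\subsection{Isomonodromy deformation}\label{sec:iso}

\begin{lem}\label{constant}
If $\theta$ is admissible for $b_0\in\Omega^\circ$, the lines $\C V_\xi^\theta$ are constant for $b$ near $b_0$.
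\end{lem}

\begin{proof}
Let $\partial$ be a coordinate derivative in $b$. By \eqref{iso}, $\s_b(\partial V_\xi^\theta)$ equals $\partial y_\xi^\theta$ minus the product of $y_\xi^\theta$ with a matrix that is affine in $x$. By Proposition \ref{canonical} and Cauchy's estimate in $b$, this solution is $\preceq_\gamma e^{\xi x}$ for $|\gamma-\theta|<\pi/2$. Lemma \ref{growth}(ii) gives $\partial V_\xi^\theta\in\C V_\xi^\theta$.
\end{proof}

\subsection{The boundary value and the proof of Theorem \ref{eqthm}}\label{sec:boundary}

The set $\Omega^\circ$ is the complement of a proper analytic subset of the convex set $\Omega$, so it is connected. By Lemmas \ref{rotate} and \ref{constant} and by \eqref{gram}, it suffices to find one integral pair.

Take $\lambda=1$ and small $(q,v)$ such that, for $p\ne p'$,
\[\Im(\xi_p-\xi_{p'})\notin2\pi\Z,\qquad\text{and}\qquad\Re\xi_p<\Re\xi_{p'}\ \text{ if }\omega_p<\omega_{p'}.\]
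Then $b\in\Omega^\circ$ and $\theta=0$ is admissible. Fix $p'\in F$ and put $\nu_p=\Im(\xi_{p'}-\xi_p)/2\pi$. We construct $V\in K_T(X)$ such that
\begin{itemize}
\item $r_{p'}(V)=1$, and $r_p(V)=0$ for all other $p$ with $\omega_p\ge\omega_{p'}$;
\item if $\omega_p<\omega_{p'}$, then $r_p(V)=o(|t|^{\nu_p})$ both as $t\to0$ and as $t\to\infty$.
\end{itemize}

Start with the class of the closure of the positive cell of $p'$, which satisfies the first condition. Treat the remaining $p$ in order of decreasing $\omega_p$. By \eqref{cells}, adding a multiple of the cell class of $p$ changes $r_p$ by an arbitrary element of $\Z[t^{\pm1}]$. It does not affect the points already treated. The expansions of $r_p$ at $0$ and at $\infty$ have integer coefficients. Subtract the terms of exponent less than $\nu_p$ in the first expansion, and the terms of exponent greater than $\nu_p$ in the second. Since $\nu_p\notin\Z$, this gives the second condition at $p$.

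For $\Re x>0$ and $\omega_p<\omega_{p'}$ we have $|e^{\xi_px}|\,|t|^{\nu_p}\le|e^{\xi_{p'}x}|$. So \eqref{leading} gives $\s_b(V)\preceq_\gamma e^{\xi_{p'}x}$ for $0<|\gamma|<\pi/2$. By Lemma \ref{growth}(ii), $\s_b(V)$ is proportional to $y^0_{\xi_{p'}}$. As $p'$ varies, the classes $V$ are unitriangular with respect to the cell basis. Hence they form a $\Z[t^{\pm1}]$-basis.

Finally, by \eqref{pairing},
\[\chi_T(V,V)=\sum_pr_p(t^{-1})\,r_p(t)\,\frac{\prod_{w<0}(1-t^{w})}{\prod_{w>0}(1-t^{-w})}.\]
As $t\to\infty$, the term of $p'$ tends to $1$ and the other terms tend to $0$. So this Laurent polynomial has constant term $1$, and $(b,0)$ is integral. \qed

\section{Application to the Gamma conjecture}\label{sec:app}

Section \ref{sec:filt} compares growth rates at $\lambda=0$ with those at small $\lambda$. Section \ref{sec:ss} proves generic semisimplicity, and Section \ref{sec:end} completes the proof of Theorem \ref{main}.

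\subsection{The Stokes filtration in the non-equivariant limit}\label{sec:filt}

Fix $\tau\in U$. For $x_0\in\C$ let $K(x_0)$ be the complex vector space obtained from $K_T(X)$ by setting $t=e^{2\pi\I x_0}$. By \eqref{eqqde}, the map $V\mapsto\s(V)(x_0z,\tau,z)$ identifies $K(x_0)$ with the space of solutions, for small $z$, of
\begin{equation}\label{x0eq}
z\frac{ds}{dz}=\big(z^{-1}E*|_{\lambda=x_0z}-\mu\big)s .
\end{equation}
In the variable $1/z$, the coefficient of this equation tends to $-E*|_{\lambda=0}$. By Perron's theorem \cite[Ch.~IV]{Co}, every nonzero solution has an \emph{exponent} $\lim|z|\log\|s\|$ along the ray $\arg z=\gamma$. Counted with multiplicity, the exponents are the numbers $-\Re(e^{-\I\gamma}u)$, where $u$ runs over the eigenvalues of the non-equivariant operator $E*_\tau$.

Let $c\in\R$ differ from all these numbers. Let $\mathcal F^\gamma_c(x_0)\subset K(x_0)$ be the subspace of solutions with exponent less than $c$.

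\begin{lem}\label{nondeg}
The pairing $\chi_T:\mathcal F^\gamma_c(-x_0)\times\mathcal F_c^\gamma(x_0)\to\C$ is perfect. The left annihilator of $\mathcal F^\gamma_c(x_0)$ is $\mathcal F^{\gamma-\pi}_{-c}(-x_0)$.
\end{lem}

\begin{proof}
By \eqref{pairing}, the pairing of $\mathcal F^{\gamma-\pi}_{-c}(-x_0)$ with $\mathcal F^\gamma_c(x_0)$ is constant in $z$ and tends to zero. The two dimensions add up to $N$. This proves the second statement.

It remains to show that $\mathcal F^{\gamma-\pi}_{-c}(-x_0)\cap\mathcal F^\gamma_c(-x_0)=0$. Let $s$ lie in this intersection and put $\zeta=e^{\I\gamma}/z$. For large $r$, the function $e^{-c\zeta}s$ has exponential type on $\Im\zeta\ge r$. It decays exponentially at both ends of the boundary line. Such a function vanishes identically \cite[Ch.~6]{Boas}.
\end{proof}

\begin{pro}\label{lattice}
The space $\mathcal F^\gamma_c(0)$ is spanned by part of a $\Z$-basis of $K(X)$, on which the Euler form has determinant $1$.
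\end{pro}

\begin{proof}
Let $\epsilon>0$ be small, and choose $b=(\log\epsilon+\I\gamma,\tau')\in\Omega^\circ$ with $\|\tau'-\tau\|\le\epsilon$. This is possible for arbitrarily small $\epsilon$, because the complement of $\Omega^\circ$ is a proper analytic subset. Choose an admissible $\theta$ with $|\theta|<\pi/2$. Let $V_j=V_{\xi_j}$ be the $\Z[t^{\pm1}]$-basis given by Theorem \ref{eqthm}.

Take $x=x_0+k$ and $z=\epsilon e^{\I\gamma}/x$, and let the integer $k$ tend to $+\infty$. For $0\ne V=\sum a_jV_j\in K(x_0)$, Proposition \ref{canonical} gives
\[|z|\log\|\s_b(V)(x)\|\longrightarrow\max_{a_j\ne0}\ \epsilon\Re\xi_j .\]
On the other hand, we pass from $\s_b(V)(x)$ to $\s(V)(x_0z,\tau,z)$ by applying \eqref{shift} $k$ times, and then moving from $\tau'$ to $\tau$ by \eqref{eqqde}. The matrices $\bS^{\pm1}$ and $\phi_i*$ are bounded near $(0,\tau,0)$, and $k|z|\to\epsilon$. So for large $k$ this changes $|z|\log\|\cdot\|$ by at most $C\epsilon$, with $C$ independent of $\epsilon$ and $x_0$. The points $1/z$ stay at bounded distance from the ray of argument $-\gamma$, so they compute the exponent of $V$.

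Choose $\epsilon$ so that $C\epsilon$ is less than the distance from $c$ to the set of exponents. Put $J=\{j:\epsilon\Re\xi_j<c\}$. Then, \emph{for every $x_0$}, the space $\mathcal F^\gamma_c(x_0)$ is spanned by the $V_j$ with $j\in J$.

By Lemma \ref{nondeg}, the Laurent polynomial $m(t)=\det(\chi_T(V_i,V_j))_{i,j\in J}$ has no zero in $\C^*$. So it is a monomial. Its constant term is a signed sum of products
\[\prod_{i\in J}\big\langle V_{\xi_i},V_{\xi_{\varpi(i)}+2\pi\I k_i}\big\rangle,\]
where $\varpi$ is a permutation of $J$ and $\sum k_i=0$. In a nonzero product, the numbers $h_\theta(\xi_{\varpi(i)}+2\pi\I k_i)-h_\theta(\xi_i)$ are nonnegative, and their sum is zero. Hence $\varpi$ is the identity and all $k_i$ vanish. The constant term is therefore $1$, and $m=1$. Now set $t=1$.
\end{proof}

\subsection{Generic semisimplicity}\label{sec:ss}

\begin{pro}\label{semisimple}
The non-equivariant product $*_\tau$ is semisimple for generic $\tau\in U$.
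\end{pro}

\begin{proof}
For $\lambda\ne0$ the product tends to that of $\C^F$ as $q\to0$. So it is semisimple on a dense open subset of $\{|\lambda|<2\}\times U$. We show that a change of $\lambda$ can be absorbed by a change of $\tau$.

Write $C_i=\phi_i*$ and $\bS=\bS_0+z\bS_1+\cdots$. The compatibility of \eqref{eqqde} and \eqref{shift} reads $z\partial_{\tau^i}\bS=\bS\,C_i(\lambda-z)-C_i(\lambda)\,\bS$. Hence
\[[\bS_0,C_i]=0,\qquad\partial_{\tau^i}\bS_0=[\bS_1,C_i]-\bS_0\,\partial_\lambda C_i .\]
By the first identity, $\bS_0$ is multiplication by an invertible element. Near a given point $(0,\tau_0)$, functional calculus gives this element a holomorphic logarithm $g=\sum g^i(\lambda,\tau)\phi_i$.

Let $\pi_j$ be the local characters of the algebra on the semisimple locus. Taking diagonal entries of the second identity in an eigenbasis gives $\partial_{\tau^i}\pi_j(g)=-\partial_\lambda\pi_j(\phi_i)$. Together with $\partial_{\tau^i}C_k=\partial_{\tau^k}C_i$, this says that the forms
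\[\alpha_j=\sum_i\pi_j(\phi_i)\,d\tau^i-\pi_j(g)\,d\lambda\]
are closed. They vanish on the holomorphic vector field $Z=\partial_\lambda+\sum g^i\partial_{\tau^i}$, so they are invariant under its flow.

This flow permutes the slices $\lambda=\mathrm{const}$, and the $\alpha_j$ determine the multiplication on the tangent spaces of the slices. Thus the flow preserves the multiplication on the semisimple locus, and by continuity everywhere. Flowing a semisimple point close to $(0,\tau_0)$ back to $\lambda=0$ gives a semisimple point close to $\tau_0$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}\label{sec:end}

Convergence is part of Theorem \ref{diffthm}. At a semisimple point, the eigenvalues of $E*$ are local coordinates \cite{Du2}. So (a) follows from Proposition \ref{semisimple}.

For (b), take $\gamma=\varphi+\pi/2$. The exponents are $c_u=-\Im(e^{-\I\varphi}u)$, and they are different for different $u$. For small $\epsilon>0$ put
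\[\Lambda_u^\pm=K(X)\cap\mathcal F^\gamma_{c_u\pm\epsilon}(0).\]
By Proposition \ref{lattice}, these lattices span the corresponding spaces, and $\chi$ has determinant $1$ on both. Hence $\Lambda_u^+=\Lambda_u^-\oplus K_u$, where $K_u$ is the left orthogonal of $\Lambda^-_u$ in $\Lambda_u^+$. The form $\chi$ also has determinant $1$ on $K_u$. By Lemma \ref{nondeg}, $K_u$ spans
\[\mathcal F^\gamma_{c_u+\epsilon}(0)\cap\mathcal F^{\gamma-\pi}_{-c_u+\epsilon}(0)=\s^{-1}(\mathcal V_u).\]
Running through the $u$ in order of increasing $c_u$ proves (b).

For (c), suppose first that the $u_i$ are distinct. Then $K_{u_i}=\Z\mathcal E_i$ with $\chi(\mathcal E_i,\mathcal E_i)=1$, and $\s(\mathcal E_i)=a_iy_i$ for a constant $a_i$. Formula \eqref{pairing} gives $a_i^2=a_i^2(\Psi_i,\Psi_i)=1$. After a change of sign, $y_i=\s(\mathcal E_i)$. The same formula identifies the Stokes matrix with $(\chi(\mathcal E_i,\mathcal E_j))$.

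At an arbitrary semisimple point, the $y_i$ solve the whole system \eqref{qde}, so the classes $\s^{-1}(y_i)$ are constant nearby. We may therefore compute them at a nearby point where the $u_i$ are distinct. If $u_i=u_j$ at the original point and $i\ne j$, then $\chi(\mathcal E_i,\mathcal E_j)=(\Psi_i,\Psi_j)=0$. So the matrix is unitriangular in the stated order. \qed

\end{document}
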